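\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\F{{\mathbf F}}
\def\Ad{{\mathbf A}}
\def\g{{\mathfrak g}}
\def\i{{\mathfrak i}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\H{{\mathfrak H}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cY{{\mathcal Y}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Cor{\mathrm{Cor}}
\def\Lie{\mathrm{Lie}}
\def\Spec{\mathrm{Spec}\,}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\sl{{\mathfrak{sl}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Abelian varieties of Mumford type in characteristic $p$]
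{The Mumford-Tate conjecture for abelian varieties of Mumford type
in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Suppose $A$ is an abelian variety over a finitely generated field $L$ of
characteristic $p>0$, and $\ell\ne p$ is a prime. Write $G_\ell(A)$ for the
identity component of the Zariski closure of the Galois action on the
rational Tate module $V_\ell(A)$. Let ${\bar W}$ be the integral closure of
the Witt ring $W({\bar L})$ in an algebraic closure of its fraction field,
and embed ${\bar W}$ in $\C$. A {\em lift} of $A$ is an abelian scheme
${\tilde A}$ over ${\bar W}$, with an isogeny from $A_{\bar L}$ to its special
fiber. Following Broe and Jiang (Definition 1.4 of \cite{BJ}), we say that $A$
{\em satisfies the Mumford-Tate conjecture} if it has a lift whose
Mumford-Tate group satisfies
$$MT({\tilde A}_\C)\times_\Q\Q_\ell=G_\ell(A).$$
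The {\em weak} form of the conjecture asks only that $G_\ell(A)$ contain the
derived group of the left side.

In \S\ref{lifts} we prove that $A$ satisfies the Mumford-Tate conjecture if
$\dim A\ge2$, $\End(A_{\bar L})=\Z$, and all the simple factors of $G_\ell(A)$
over ${\bar\Q}_\ell$ have type $A_1$. We do this by classifying such abelian
varieties. Each is isogenous over ${\bar L}$ to the generic member of the
reduction of one of Mumford's families \cite{Mumford} over a Shimura curve.
There is no hypothesis on $p$, on the Newton polygon of $A$, or on the
transcendence degree of $L$.

The first case is that of a fourfold on whose Tate module the derived group
of $G_\ell(A)$ acts, over ${\bar\Q}_\ell$, as the tensor product of three
standard representations of $\SL_2$. Broe and Jiang call these fourfolds
{\em of cohomological Mumford type}. They prove the weak conjecture for all
other fourfolds, and leave this case as an open problem
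(Theorem 1.8 of \cite{BJ} and its footnote). Our theorem solves that problem,
so the weak conjecture holds for every abelian fourfold in characteristic $p$.
We prove nothing about the corresponding problem over number fields.

For ordinary abelian varieties the conjecture was formulated by Jiang
\cite{Jiang}. The closest earlier results are those of Xia \cite{Xia1},
\cite{Xia2}, who lifted families of fourfolds to Mumford curves under further
hypotheses, among them that the base is a proper curve and the generic fiber
is ordinary.

We do not lift the base. We show instead that a Frobenius torus produces
Hecke correspondences on it. These force the monodromy Lie algebra to be
spanned by endomorphisms at a supersingular point, and those endomorphisms
determine the Shimura curve. The use of automorphisms of one fiber, together
with the finiteness of a set of supersingular points, comes from Chai's work
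on Hecke orbits \cite{Chai}. The passage from isocrystals of rank two to
one-dimensional $p$-divisible groups appears in \cite{Xia1} and
\cite{Krish}. We depend on the independence theorems of Chin \cite{Chin} and
D'Addezio \cite{DA}, and on Carayol's description \cite{Carayol} of
supersingular points.

\section{Notation and preliminary results}
\label{notation}

Let $k={\bar\F}_p$, $W=W(k)$, and $K_0=W[1/p]$. Varieties and curves over $k$
are smooth and connected. Write $\End^0$ for $\End\otimes\Q$. If $\cA$ is an
abelian scheme in characteristic $p$, let $\cM(\cA)$ denote the dual of its
Dieudonn\'e $F$-isocrystal. A subscript $x$ denotes the fiber at a point $x$.

The {\em centroid} of a Lie algebra is the algebra of linear maps that commute
with the adjoint action. If $B$ is a quaternion algebra, let $B^0$ and $B^1$
denote its elements of trace $0$ and of norm $1$. In characteristic zero, a
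form of $\sl_2^n$ is $B^0$ for a canonical quaternion algebra $B$ over its
centroid, and the centroid is \'etale of degree $n$. We often use the following
consequence of Schur's lemma:
\begin{itemize}
\item[$(*)$] if $\g\subseteq\End(V)$ is a semisimple Lie algebra acting
absolutely irreducibly, then its normalizer is the sum of $\g$ and the scalars.
\end{itemize}

If $B$ is a quaternion algebra over a number field $F$, let $\Cor(B)$ denote its
corestriction to $\Q$. The invariant of $\Cor(B)$ at a place of $\Q$ is the sum
of the invariants of $B$ above that place. There is a natural homomorphism
$\rho:B^1\to\Cor(B)^\times$ of algebraic groups over $\Q$, which over ${\bar\Q}$
is the tensor product of the standard representations. Its derivative embeds
$B^0$ in $\Cor(B)$. Each of $\rho(B^1)$ and $B^0$ generates $\Cor(B)$.

\begin{defn}
Suppose $\cA$ is an abelian scheme of relative dimension $g\ge2$ over a variety
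$X$ over $k$. Let $\g_\ell(\cA)\subseteq\End(V_\ell(\cA))$ be the local system
of Lie algebras of the Zariski closure of the image of $\pi_1(X)$. We say $\cA$
is {\em of Mumford type} if the fibers of $\g_\ell(\cA)$ are forms of $\sl_2^n$,
for some $n$, and act absolutely irreducibly.
\end{defn}

For such an $\cA$, the geometric generic fiber has endomorphism ring $\Z$.
Since $\g_\ell(\cA)$ is semisimple, the image of $\pi_1(X)$ is open in the
$\Q_\ell$-points of its Zariski closure. If $x\in X(k)$, let $T_x$ denote the
{\em Frobenius torus}, i.e., the identity component of the Zariski closure, in
the $\Q$-group $\End^0(\cA_x)^\times$, of the group generated by a Frobenius
endomorphism of $\cA_x$.

\begin{thm}
\label{indep}
Suppose $\cA/X$ is of Mumford type for one prime $\ell\ne p$. Then it is of
Mumford type for all $\ell\ne p$, with the same $n$. Further:
\begin{enumerate}
\item[(i)] $\cM(\cA)$ is overconvergent, and is irreducible as an overconvergent
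$F$-isocrystal on any model of $X$ over a finite field to which $\cA$ descends;
\item[(ii)] $\End(\cM(\cA))$ has a canonical direct summand $\g(\cA)$, closed
under the bracket, whose fibers are forms of $\sl_2^n$ acting absolutely
irreducibly;
\item[(iii)] the formation of $\g(\cA)$ commutes with quasi-isogenies, and with
every pullback $h:X'\to X$ such that $\g_\ell(h^*\cA)=h^*\g_\ell(\cA)$, in
particular with dominant pullbacks;
\item[(iv)] if $X$ is a curve, there are infinitely many $x\in X(k)$ such that,
for all $\ell\ne p$, $T_x\times\Q_\ell$ is a maximal torus of the connected group
with Lie algebra $\Q_\ell\oplus\g_\ell(\cA)_x$.
\end{enumerate}
\end{thm}

\begin{proof}
Descend to a finite field $\F_q$ over which $X$ has a point. By $(*)$, the
arithmetic $\ell$-adic monodromy group has Lie algebra
$\Q_\ell\oplus\g_\ell(\cA)_x$. The isocrystal $\cM(\cA)$ is overconvergent by
\cite{Etesse}. With its $q$-Frobenius, it forms a compatible system with the
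$V_\ell(\cA)$. For a semisimple compatible system on a smooth variety over $\F_q$,
the identity component of the monodromy group and its tautological
representation are independent of the place after extension of scalars, places
above $p$ included (Theorem 1.2.1 of \cite{DA}, extending \cite{Chin}). Thus the
semisimplification of each member of our system is irreducible, and so is each
member. This proves the first assertion and (i).

Let $\g(\cA)$ correspond to the derived Lie algebra of the overconvergent
monodromy group. It is a direct summand, since the trace form is non-degenerate
on it. It is stable under the absolute Frobenius, because Frobenius pullback is a
semilinear tensor autoequivalence that takes $\cM(\cA)$ to itself. We always have
$\g(h^*\cA)\subseteq h^*\g(\cA)$, and in the situation of (iii) the ranks agree.
For the same reason $\g(\cA)$ does not depend on $q$. Part (iv) is Serre's theorem
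on Frobenius tori (see \cite{Serre} and \S5 of \cite{Chin}).
\end{proof}

Let $R=k[[t]]$. We view $F$-isocrystals over $R$ as modules over $W[[t]][1/p]$
with a connection and a Frobenius, relative to the lift $\sigma$ with
$\sigma(t)=t^p$. Passage to the closed fiber is exact and faithful.

\begin{thm}
\label{known}
\begin{enumerate}
\item[(i)] {\rm (Main Theorem 1 of \cite{dJ})} The Dieudonn\'e functor is an
anti-equivalence between $p$-divisible groups and Dieudonn\'e crystals over $R$.
\item[(ii)] {\rm (\S2.7 of \cite{Katz})} An $F$-isocrystal over $R$ with only one
generic slope is constant.
\item[(iii)] {\rm (\S4 of \cite{Drinfeld})} Suppose $E$ is a finite extension of
$\Q_p$, and $\cG_0$ is a $p$-divisible group over $k$ of dimension one and height
$2[E:\Q_p]$, with an action of $\cO_E$. Then $\cG_0$ has a deformation over a power
series ring $k[[u]]$ in one variable, from which every deformation over $R$
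compatible with the $\cO_E$-action is obtained by a substitution
$u\mapsto f\in tR$.
\item[(iv)] A quasi-isogeny or endomorphism of the closed fibers of abelian schemes
over $R$ lifts to $R$, up to an integer multiple, if the induced map of
$F$-isocrystals does.
\end{enumerate}
\end{thm}

Part (iv) follows from (i), the Serre-Tate theorem, and Grothendieck's existence
theorem.

\section{Formal arcs}
\label{arcs}

\begin{defn}
An {\em arc} is a pair $(\cA,\g)$ over $R$ obtained by pulling back an abelian
scheme of Mumford type, and the Lie algebra of Theorem \ref{indep}ii, along a
$k$-morphism $\Spec R\to X$ that takes the generic point to the generic point.
\end{defn}

There is an arc centered at every $x\in X(k)$: send local parameters at $x$ to
algebraically independent elements of $tR$. If $X$ is a curve, {\em the} arc at $x$
is the one given by the completed local ring. The geometric generic fiber of an arc
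has endomorphism ring $\Z$. It is therefore not isogenous to an abelian variety
defined over $k$, and in particular it is not supersingular.

\begin{lem}
\label{slopes}
Suppose $(\cA,\g)$ is an arc. The centroid of $\g$ is the constant $F$-isocrystal
attached to a product $\prod E_j$ of finite extensions of $\Q_p$. In the resulting
decomposition $\g=\bigoplus\g_{E_j}$, all summands but one are constant of slope $0$.
If $\g_E$ is the remaining summand and $d=[E:\Q_p]$, then the generic slopes of $\g_E$
are $-1/d$, $0$, $1/d$, each with multiplicity $d$. Each geometric simple factor of a
fiber of $\g_E$ acts through a multiple of the standard representation.
\end{lem}

\begin{proof}
Consider the geometric generic fibers. The slopes give a grading of the centroid.
The centroid is finite-dimensional and reduced, so this grading is trivial.
Theorem \ref{known}ii gives the first assertion.

Let $\nu$ be the endomorphism of the fiber of $\cM(\cA)$ that multiplies the part of
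slope $\lambda$ by $\lambda$. It normalizes the fiber of $\g$, so by $(*)$ it is the
sum of a scalar and an element of that fiber. After extending scalars, write the
representation as $\bigotimes_{i=1}^n\mathrm{Sym}^{m_i}$ with $m_i\ge1$. Let
$-\delta_i,0,\delta_i$, with $\delta_i\ge0$, be the eigenvalues of $\nu$ on the $i$th
simple factor. The slopes of $\cM(\cA)$ lie in an interval of length one and are not
all equal, so
$$0<\sum_i m_i\delta_i\le1.$$
Frobenius permutes the components of $E_j\otimes K_0$ transitively and preserves each
slope summand of $\g_{E_j}$. Hence $\delta_i$ has the same value for all $[E_j:\Q_p]$
factors belonging to $E_j$. By the Dieudonn\'e-Manin theorem, $[E_j:\Q_p]$ times this
value is an integer. So there is exactly one $j$ for which the value is non-zero, and
for the factors belonging to it we have $\delta_i=1/[E_j:\Q_p]$ and $m_i=1$. The other
summands are constant by Theorem \ref{known}ii.
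\end{proof}

We call $\g_E$ the {\em active summand}. Since $g\ge2$, the lemma also shows that
$n\ge2$.

\begin{lem}
\label{module}
With the notation of Lemma \ref{slopes}:
\begin{enumerate}
\item[(i)] there is a $p$-divisible group $\cG$ over $R$ of dimension one and height
$2d$, with an action of $\cO_E$, such that $\g_E$ is the Lie algebra of $E$-linear
endomorphisms of trace zero of the $F$-isocrystal of $\cG$;
\item[(ii)] given two arcs and an isomorphism $\theta$ between the closed fibers of
their active summands, compatible with brackets and Frobenius, the groups $\cG_1$ and
$\cG_2$ can be chosen so that $\theta$ comes from an $\cO_E$-linear isomorphism of their
closed fibers. Here the two fields $E$ are identified by $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi$ be a uniformizer of $E$, and let $q=p^f$ be the order of its residue field.
Choose one factor $S$ of the ring $\cO_E\otimes_{\Z_p}W[[t]]$. Then
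$S=\cO_{\breve E}[[t]]$, where ${\breve E}$ is the completed maximal unramified extension
of $E$, and $\tau=\sigma^f$ acts on $S$. An $F$-isocrystal with an action of $E$ is
equivalent to its component over $S[1/p]$, with its connection and $\tau$-linear
Frobenius. The component of $\g_E$ is $\cQ^0$ for a quaternion algebra $\cQ$ over
$S[1/p]$, which inherits a Frobenius and a connection by derivations.

Let $\cO_\cE$ be the completion of the discrete valuation ring $S_{(\pi)}$, and let $\cE$
be its fraction field. With the valuation of $\pi$ normalized to be $1$, the $\tau$-module
$\cQ^0\otimes\cE$ has slopes $-1,0,1$. The first step of its slope filtration is a stable
line of slope $-1$ (see \S14.4 of \cite{Kedbook}). This line is isotropic for the norm form,
since its slope is not zero. So we may identify $\cQ\otimes\cE$ with $M_2(\cE)$ in such a
way that the line consists of the strictly upper triangular matrices. Frobenius then has the
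form $m\mapsto b_\cE\tau(m)b_\cE^{-1}$ with
$$b_\cE=\begin{pmatrix}1&c\\0&\pi\epsilon\end{pmatrix},\qquad
c\in\cE,\quad\epsilon\in\cO_\cE^\times.$$
After conjugating by a diagonal matrix of powers of $\pi$, we may assume $c\in\cO_\cE$.

The algebra $\cQ\cap M_2(\cO_\cE)$ is a finite reflexive module over the two-dimensional
regular local ring $S$, so it is free. It is an Azumaya algebra in codimension one, and
hence everywhere. Since $S$ is strictly henselian, it is isomorphic to $M_2(S)$. Since
$S[1/p]$ is a principal ideal domain, Frobenius is given by $m\mapsto b\tau(m)b^{-1}$ for
some $b\in\GL_2(S[1/p])$. Up to a scalar, $b$ lies in
$\GL_2(\cO_\cE)b_\cE\GL_2(\cO_\cE)$. Multiplying $b$ by a power of $\pi$, we obtain
$$b\in M_2(S),\qquad\det b\in\pi S^\times.$$

The map $v\mapsto bv$ is an isogeny from $(S^2,\tau(b)\tau)$ to $(S^2,b\tau)$. We may
therefore replace $b$ by $\tau(b)$, and assume $db\equiv0\pmod p$. A connection $d+\omega$
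on $S^2$ is compatible with $b\tau$ exactly when
\begin{equation}
\label{horizontal}
\omega=b\,\tau^*(\omega)\,b^{-1}-db\cdot b^{-1}.
\end{equation}
We have $\pi b^{-1}\in M_2(S)$ and $\tau^*(dt)=qt^{q-1}dt$. So the right side of
(\ref{horizontal}) preserves $M_2(S)dt$ and is a $t$-adic contraction, and there is a
solution $\omega\in M_2(S)dt$. The contraction also shows that, modulo scalars,
(\ref{horizontal}) has only one solution over $S[1/p]$. Therefore $\omega$ induces the
given connection on $\cQ$. After one more pullback by $\tau$ we have
$\omega\equiv0\pmod p$, so the connection is topologically quasi-nilpotent.

Let $N_0=S^2$ and $N=\bigoplus_{i=0}^{f-1}(\sigma^i)^*N_0$. Define $\sigma^*N\to N$ to be
the identity on the first $f-1$ summands and $b:\tau^*N_0\to N_0$ on the last. Its cokernel
is isomorphic to $S/\pi=R$. Thus $N$ is a Dieudonn\'e crystal with an action of $\cO_E$, and
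Theorem \ref{known}i proves (i).

For (ii), use the same factor $S$ for both arcs. The closed fibers of the modules $N_0$ are
lattices $\Lambda_i$ in two-dimensional ${\breve E}$-spaces with Frobenius $\varphi_i$. By the
Skolem-Noether theorem, $\theta$ is induced by a linear map $\psi$ with
$\psi\varphi_1=c\varphi_2\psi$ for some $c\in{\breve E}^\times$. Determinants show that $c$ is a
unit. Every unit has the form $\tau(a)/a$, so after rescaling $\psi$ we may assume $c=1$.
Identify the two spaces by $\psi$, and write $\varphi$ for their Frobenius.

Every $\varphi$-stable lattice has the form $\pi^a\varphi^r\Lambda_1$ with $a,r\in\Z$. Indeed, if
the slopes are $0$ and $1$, such a lattice is the sum of its two slope components. If the slope
is $1/2$, then $\varphi^2\Lambda=\pi\Lambda$ for each stable lattice $\Lambda$, and the stable
lattices form a single chain under $\varphi$. So $\Lambda_2=\pi^a\varphi^r\Lambda_1$, and we may
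assume $r\ge0$ by symmetry. Now replace the module $N_0$ of the first arc by $(\tau^r)^*N_0$,
using the isogeny given by $\pi^a$ times the $r$th power of Frobenius.
\end{proof}

\begin{rem}
\label{twopolygons}
The closed fiber of $\cG$ either has the generic Newton polygon or is isoclinic. Since the
endomorphism $\nu$ above is determined by its trace and its action on $\g$, the closed fiber of
$\cA$ accordingly either has the generic Newton polygon or is supersingular. In the second case,
the Frobenius invariants in the closed fiber of $\g_E$ are the trace zero elements of the
quaternion division algebra over $E$.
\end{rem}

\begin{prop}
\label{transport}
Suppose $(\cA_1,\g_1)$ and $(\cA_2,\g_2)$ are arcs, and $u$ is a quasi-isogeny of their closed
fibers that carries the fiber of $\g_1$ to the fiber of $\g_2$, and one active summand to the other.
Then there are injective local $k$-homomorphisms $a_1,a_2:R\to k[[s]]$ such that $u$ lifts to a
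quasi-isogeny $a_1^*\cA_1\to a_2^*\cA_2$. The condition on active summands is automatic if the closed
fibers are not supersingular.
\end{prop}

\begin{proof}
The last assertion holds because the active summand is then the only summand of the closed fiber that
has non-zero slopes.

We first show that, over a power series ring in one variable, $u$ lifts as soon as the isomorphism of
Lie algebras that it induces lifts. Given such a lift, $\Hom_\g(\cM(\cA_1),\cM(\cA_2))$ is an
$F$-isocrystal. By Schur's lemma its closed fiber is the line spanned by $u$. It is constant by
Theorem \ref{known}ii, so $u$ lifts by Theorem \ref{known}iv. The same argument applies to an arc and
the constant family on its closed fiber. These are not isogenous, so the active summand of an arc is
never constant.

Choose $\cG_1$ and $\cG_2$ as in Lemma \ref{module}ii, and regard them as deformations of the same
$\cG_0$. They are given by $f_1,f_2\in tR$ as in Theorem \ref{known}iii, and $f_1f_2\ne0$ by what we have
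just seen. Parametrize a branch through the origin of the formal curve $f_1(t_1)=f_2(t_2)$ by
$t_i=a_i(s)$. The $a_i(s)$ are not both zero, and if one were zero the equation would force the other
to be zero. So they define injective homomorphisms, and $a_1^*\cG_1\cong a_2^*\cG_2$ as deformations of
$\cG_0$. This lifts the isomorphism of active summands. The other summands are constant, so the whole
isomorphism of Lie algebras lifts.
\end{proof}

Suppose $\cA_1$ and $\cA_2$ are of Mumford type over projective curves $C_1$ and $C_2$. A
{\em correspondence} between them consists of a projective curve $Z$, finite maps $a_i:Z\to C_i$, and a
quasi-isogeny $f:a_1^*\cA_1\to a_2^*\cA_2$. Call a quasi-isogeny between two fibers {\em admissible} if it
respects the fibers of $\g$ and of all the $\g_\ell$. By Theorem \ref{indep}iii, every fiber $f_z$ of a
correspondence is admissible.

\begin{cor}
\label{corr}
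Suppose $x_i\in C_i(k)$, and $u:\cA_{1,x_1}\to\cA_{2,x_2}$ satisfies the hypotheses of Proposition
\ref{transport} for the arcs at $x_1$ and $x_2$. Then there are a correspondence $(Z,a_1,a_2,f)$ and a
point $z\in Z(k)$ with $a_i(z)=x_i$ and $f_z=u$.
\end{cor}

\begin{proof}
The two maps $\Spec k[[s]]\to C_i$ and the lift of $u$ are defined over a finitely generated
$k$-subalgebra $R_0$ of $k[[s]]$. Both maps $\Spec R_0\to C_i$ are dominant. Choose an irreducible curve in
$\Spec R_0$ through the point $s=0$ and through a point that lies over neither $x_1$ nor $x_2$. Let $Z$ be
its smooth projective model. The quasi-isogeny extends over $Z$ by the N\'eron property.
\end{proof}

\section{Supersingular points}
\label{super}

The following lemma is an analogue of a theorem of Noot \cite{Noot} over number fields.

\begin{lem}
\label{good}
An abelian scheme of Mumford type over a curve has potentially good reduction at every point at infinity.
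\end{lem}

\begin{proof}
Descend to a finite field. After a finite covering, assume that the reduction is semistable and the
arithmetic $\ell$-adic monodromy group is connected. Over ${\bar\Q}_\ell$, write $\g_\ell$ as the sum of its
simple factors $L_1,\dots,L_n$. These are lisse sheaves of rank three, pure of weight $0$. They are the only
irreducible constituents of rank three of $\End(V_\ell)\otimes{\bar\Q}_\ell$.

Suppose the reduction at $\infty$ is bad. The monodromy operator $N\in\g_\ell$ is non-zero, and $N^2=0$ on
$V_\ell$. On $\bigotimes\mathrm{Sym}^{m_i}$, a nilpotent element with non-zero components in the factors
$i\in I$ has non-zero $(\sum_{i\in I}m_i)$th power. So $N$ lies in one factor, say $L_1$, and $m_1=1$. Then $N$
has rank $g$, the reduction is toric, and the generic fiber is ordinary.

A Frobenius element at $\infty$ has an eigenvalue of non-zero weight on $L_1$, with eigenvector $N$. For
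$j\ne1$ the sheaf $L_j$ is lisse at $\infty$, so it has weight $0$ there (1.8.10 of \cite{WeilII}). By Theorem
VII.6 of \cite{Lafforgue}, every element of $\Gal({\bar\Q}/\Q)$, applied to Frobenius traces, takes irreducible
lisse sheaves with finite determinant to sheaves of the same kind. It permutes the constituents of
$\End(V_\ell)$, whose traces are rational, so it permutes the $L_j$. By Theorem 9.8 of \cite{Constantes}, it
respects the semisimplified representations of the Weil group at $\infty$. Therefore it fixes $L_1$, and $L_1$
has rational traces.

Choose an ordinary point $x$ as in Theorem \ref{indep}iv. Let $\alpha_j,1,\alpha_j^{-1}$ be the Frobenius
eigenvalues on $L_j$ at $x$. The $\alpha_j$ are not roots of unity, and they have absolute value $1$ at all
places not above $p$. So $w(\alpha_2)\ne0$ for some $p$-adic valuation $w$ of ${\bar\Q}$. Likewise $\alpha_1$ is
a non-unit at some $p$-adic valuation, and hence at all of them, since $\alpha_1+\alpha_1^{-1}\in\Q$. For some
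$\beta$, the eigenvalues on $V_\ell$ include $\beta$, $\beta\alpha_1$, $\beta\alpha_2$, and
$\beta\alpha_1\alpha_2$. On these $w$ takes at least three values, contradicting the assumption that $x$ is
ordinary.
\end{proof}

\begin{defn}
A {\em datum} is a triple $(F,B,\p)$, where $F$ is a totally real field of odd degree $n\ge3$, $\p$ is a prime of
$F$ above $p$, and $B$ is a totally definite quaternion algebra over $F$, ramified at $\p$, such that $\Cor(B)$ is
ramified exactly at $p$ and $\infty$.

Suppose $\cA$ is of Mumford type over a curve $C$, and $y\in C(k)$. We say $(\cA,y)$ {\em has datum $(F,B,\p)$} if
$\cA_y$ is supersingular and there is an isomorphism $\Cor(B)\cong\End^0(\cA_y)$ under which
$B^0\otimes_\Q K_0=\g(\cA)_y$, and under which the active summand of the arc at $y$ corresponds to the factor $F_\p$
of $F\otimes\Q_p$.
\end{defn}

\begin{prop}
\label{rational}
Suppose $\cA$ is of Mumford type over a projective curve $C$. Then there is a point $y\in C(k)$ such that $(\cA,y)$
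has a datum.
\end{prop}

\begin{proof}
If the Newton polygon were constant on $C$, then $\cM(\cA)$ would have a non-trivial slope filtration by convergent
$F$-isocrystals (see \S2.6 of \cite{Katz} and \S4 of \cite{Kednotes}). On a projective curve these are overconvergent,
contrary to Theorem \ref{indep}i. So by Remark \ref{twopolygons} the set of supersingular points of $C$ is non-empty.
It is finite, since the generic fiber is not supersingular. Let $y$ be one of them.

{\em Step 1: a correspondence.} Choose a point $x$ as in Theorem \ref{indep}iv, and a prime $\ell\ne p$ that splits
completely in a splitting field $E'$ of $T_x$. Put $V=V_\ell(\cA_x)$. Let $H\subseteq\GL(V)$ be the connected group with
Lie algebra $\g_\ell(\cA)_x$, and let $K\subseteq\GL(V)$ be the image of $\pi_1(C,x)$. The norm map
$T_x(E'\otimes\Q_\ell)\to T_x(\Q_\ell)$ is surjective, so $T_x(\Q)$ is dense in $T_x(\Q_\ell)$ by weak approximation in $E'$.
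Choose $u\in T_x(\Q)$ such that $|\alpha(u)|_\ell\ne1$ for every root $\alpha$ of $H$.

A Frobenius endomorphism of $\cA_x$ acts on $\cM(\cA)_x$ through a power of the crystalline Frobenius, so it normalizes
$\g(\cA)_x$. Therefore $T_x$ normalizes $\g(\cA)_x$. Being connected, it preserves each simple factor. Corollary \ref{corr}
now gives a correspondence $(Z,a_1,a_2,f)$ from $\cA$ to itself, and a point $z$ above $(x,x)$ with $f_z=u$.

Let $\Lambda\subseteq\GL(V)$ be the group generated by $K$ and $u$. For each root group $U_\alpha$, the group
$K\cap U_\alpha(\Q_\ell)$ is open in $U_\alpha(\Q_\ell)$. Its conjugates by the powers of $u$ exhaust $U_\alpha(\Q_\ell)$. Thus
$U_\alpha(\Q_\ell)\subseteq\Lambda$.

{\em Step 2: recurrence.} Let ${\tilde C}\to C$ be the pro-\'etale covering with group $K$. A $k$-point of ${\tilde C}$ is a
pair $(c,\eta)$, where $c\in C(k)$ and $\eta:V\to V_\ell(\cA_c)$ is obtained by parallel transport. We claim:
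\begin{itemize}
\item[] for every $h\in\Lambda$ and every $(c,\eta)$, there are a pair $(c',\eta')$ and an admissible quasi-isogeny
$\phi:\cA_c\to\cA_{c'}$ with $\eta'^{-1}\phi\eta=h$.
\end{itemize}
The set of $h$ with this property contains $K$ and is closed under products, so it suffices to treat $u$ and $u^{-1}$. The
maps $a_i$ lift to pointed maps ${\tilde a}_i$ from the universal covering of $(Z,z)$ to ${\tilde C}$. In the resulting
trivializations, $f$ acts on $V$ by the constant matrix $u$. Each ${\tilde a}_i$ is surjective on $k$-points, being a limit of
finite surjective maps of projective curves. This proves the claim.

Fix a pair $(y,\eta)$, and use $\eta$ to identify $V$ with $V_\ell(\cA_y)$. Let $\Gamma\subseteq\End^0(\cA_y)^\times$ be the group
of admissible quasi-isogenies from $\cA_y$ to itself. Apply the claim at $(y,\eta)$. The points $c'$ that occur are supersingular,
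so they form a finite set $\{y_1,\dots,y_r\}$. For each $j$, fix an admissible $\phi_j:\cA_y\to\cA_{y_j}$ and a pair
$(y_j,\eta_j)$, and put $h_j=\eta_j^{-1}\phi_j\eta$. If $\phi:\cA_y\to\cA_{y_j}$ is admissible, then $\phi_j^{-1}\phi\in\Gamma$.
Therefore
\begin{equation}
\label{cocompact}
\Lambda\subseteq\bigcup_{j=1}^rKh_j\Gamma.
\end{equation}

{\em Step 3: rationality.} Let $I$ be the Zariski closure of $\Gamma$ in the $\Q$-group $\End^0(\cA_y)^\times$. Let $\dagger$ be the
Rosati involution of a polarization of $\cA$. An element $\gamma\in\Gamma$ normalizes $\Lie(H)$, which consists of skew elements, so
$\gamma^\dagger\gamma$ centralizes $\Lie(H)$ and is a scalar. By the positivity of $\dagger$, the group $I(\R)$ is compact modulo
scalars. Hence $I$ is reductive, and the variety $\GL(V)/I_{\Q_\ell}$ is affine.

By (\ref{cocompact}), the image of $U_\alpha(\Q_\ell)$ in this variety is bounded. A polynomial that is bounded on $\Q_\ell$ is
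constant, so $U_\alpha\subseteq I_{\Q_\ell}$. Thus $H\subseteq I_{\Q_\ell}$. Let $\i\subseteq\End^0(\cA_y)$ be the derived algebra of
$\Lie(I)$. Since $I$ normalizes $\Lie(H)$, it follows from $(*)$ that
$$\i\otimes\Q_\ell=\Lie(H).$$
In particular $\i$ is a form of $\sl_2^n$ over $\Q$. The group $I$ also normalizes $\g(\cA)_y$. By $(*)$, and since the dimensions agree,
$$\i\otimes K_0=\g(\cA)_y.$$

{\em Step 4: the datum.} Write $\i=B^0$, where $B$ is a quaternion algebra over an \'etale $\Q$-algebra $F$ of degree $n$. By
compactness, $F$ is totally real and $B$ is totally definite. Since $\i\otimes\Q_p$ is the space of Frobenius invariants in
$\g(\cA)_y$, the algebra $F\otimes\Q_p$ is the algebra $\prod E_j$ of Lemma \ref{slopes} for the arc at $y$. Let $F_\p$ be the factor that
gives the active summand. Then $B$ is ramified at $\p$ by Remark \ref{twopolygons}.

If $F$ were not a field, a non-zero ideal of $\i$ would lie in the closed fiber of the constant summands of $\g$. By Theorem
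\ref{known}iv its elements would lift to the arc, whose generic fiber has only scalar endomorphisms. So $F$ is a field.

The representation of $\i$ in the central simple $\Q$-algebra $\End^0(\cA_y)$ has a Galois-invariant highest weight $(m_1,\dots,m_n)$.
Galois permutes the $n$ simple factors transitively, and some $m_i$ equals $1$ by Lemma \ref{slopes}. So all the $m_i$ equal $1$. Since $V$
is symplectic, $n$ is odd. The algebras $\End^0(\cA_y)$ and $\Cor(B)$ are now quotients of the enveloping algebra of $B^0$ by ideals that
agree over ${\bar\Q}$, so they are isomorphic compatibly with $B^0$. Finally, $\End^0(\cA_y)$ is ramified exactly at $p$ and $\infty$.
\end{proof}

\section{Mumford curves}
\label{curves}

Suppose $(F,B,\p)$ is a datum, and fix an embedding $F\subset\R\subset\C$. Let $D$ be the quaternion algebra obtained from $B$ by changing
the invariants at $\p$ and at this real place. Then $\Cor(D)$ is split, so $\Cor(D)=\End(V_D)$ for a $\Q$-vector space $V_D$ of dimension
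$2^n$. Let $G\subseteq\GL(V_D)$ be the algebraic group generated by $\rho(D^1)$ and the scalars.

We recall Mumford's construction (\S4 of \cite{Mumford} for $n=3$, and \S5 of \cite{VZ} in general). Since $n$ is odd, $\rho(D^1)$ preserves a
symplectic form. Through the factor $\SL_2(\R)$ of $D^1(\R)$, each point of the upper half plane $\H$ defines a polarized complex structure on
$V_D\otimes\R$. Let $\Ad$ be the ring of finite ad\`eles of $F$ with the $\p$-component omitted, and identify $D^1(F_\p)$ with $\SL_2(F_\p)$. For a
small compact open subgroup $U=U_pU^p$ of $D^1(\Ad)$, let
$$Y_U=D^1(F)\backslash\bigl(\H\times\SL_2(F_\p)/\SL_2(\cO_\p)\times D^1(\Ad)/U\bigr).$$
This is a projective curve, connected by strong approximation. A lattice in $V_D$ whose completion is stable under $\SL_2(\cO_\p)\times U$ defines an
abelian scheme $M$ over $Y_U$. Both $Y_U$ and $M$ are defined over ${\bar\Q}$. The fiber of $M$ at a point of $Y_U(\C)$ has Mumford-Tate group $G$
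unless the point is special, and special points are algebraic.

Over $\varprojlim Y_U$ the Tate module of $M$ is the constant sheaf $V_D\otimes\Q_\ell$, and $D^1(\Ad)$ acts on this limit. For $h\in D^1(\Ad)$, the
identity of $V_D$ defines a quasi-isogeny $f_h:M\to h^*M$. It acts on $V_D\otimes\Q_\ell$ by $\rho(h_\ell)^{-1}$, and it is a prime-to-$p$ quasi-isogeny
if $h_p\in U_p$.

Let $\cO\subset{\bar\Q}$ be the valuation ring of a place above $\p$, and identify its residue field with $k$.

\begin{thm}[Morita \cite{Morita}; Carayol, \S\S6 and 11 of \cite{Carayol}]
\label{carayol}
For small $U$, the curves $Y_U$ have smooth projective models $\cY_U$ over $\cO$. The transition maps are finite and \'etale, and the action of $D^1(\Ad)$
extends to $\varprojlim\cY_U$. There are a $k$-point ${\tilde y}$ of $\varprojlim\cY_U$ and an isomorphism $B\otimes_F\Ad\cong D\otimes_F\Ad$ such that
$B^1(F)$ fixes ${\tilde y}$. The action of $B^1(F)$ on the completed local ring of the special fiber at ${\tilde y}$ is continuous for the $\p$-adic topology
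on $B^1(F)$.
\end{thm}

Carayol works with $D^\times$, and the $Y_U$ form one geometric connected component of his tower. The point ${\tilde y}$ is a supersingular point, and the last
action is the Lubin-Tate action of $B^1(F_\p)$.

\begin{prop}
\label{mumford}
Fix a small $U$, let $Y$ be the special fiber of $\cY_U$, and let $y'\in Y(k)$ be the image of ${\tilde y}$. Then $M$ has good reduction at the generic point of $Y$,
and its reduction extends to an abelian scheme ${\bar M}$ of Mumford type over $Y$. Specialization identifies $\g_\ell({\bar M})$ with $D^0\otimes_\Q\Q_\ell$, and
$({\bar M},y')$ has datum $(F,B,\p)$.
\end{prop}

\begin{proof}
Work over a finite extension $W'$ of $W$ over which $\cY_U$ is defined, and over whose fraction field $M$ is defined. The coverings in the tower are \'etale over
$\cY_U$, so they define a lisse sheaf on $Y$ with fiber $V_D\otimes\Q_\ell$. Since $\cY_U$ is proper, this sheaf extends to $\cY_U$ over $W'$. Its monodromy group is the
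closure of an arithmetic subgroup of $\rho(D^1)$, which is Zariski dense. On the geometric generic fiber the sheaf is isomorphic to $V_\ell(M)$ and is absolutely irreducible.
So on the generic fiber the two sheaves differ by a character of the absolute Galois group of $W'[1/p]$. Both determinants are trivial, so the character has finite order, and
we may enlarge $W'$ to make it trivial. The criterion of N\'eron-Ogg-Shafarevich, applied first at the generic point of $Y$ and then at the closed points of $Y$, gives
${\bar M}$ with the stated monodromy.

Each $f_h$ is defined at a finite level of the tower. It reduces at the generic point of the special fiber, and so defines a correspondence from ${\bar M}$ to itself. For
$\beta\in B^1(F)$, the fiber of $f_\beta$ at ${\tilde y}$ is therefore an admissible element of $\End^0({\bar M}_{y'})^\times$. It acts on the Tate module by $\rho(\beta)^{-1}$,
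where we identify $\Cor(B)\otimes\Q_\ell$ with $\End(V_D\otimes\Q_\ell)$. These elements span $\Cor(B)$. Comparing dimensions, we see that $\End^0({\bar M}_{y'})=\Cor(B)$ and that
${\bar M}_{y'}$ is supersingular. Since $B^1(F)$ is Zariski dense, $B^0$ normalizes $\g({\bar M})_{y'}$. As in Step 3 above,
$$B^0\otimes_\Q K_0=\g({\bar M})_{y'}.$$

It remains to identify the active summand. Let $R$ be the completed local ring at $y'$. Take $\beta_\infty\in U_p$, viewed as an element of $\prod_{\q\mid p}B^1(F_\q)$ with trivial
$\p$-component. By weak approximation it is the limit of a sequence $\beta_i\in B^1(F)$. Fix $m\ge1$. For large $i$, the element $\beta_i$ acts trivially on $R/t^m$, and $f_{\beta_i}$ is
prime to $p$. Hence $\rho(\beta_i)^{-1}$ lifts to an endomorphism of ${\bar M}[p^\infty]$ over $R/t^m$. By the rigidity of $p$-divisible groups, lifts to $R/t^m$ are unique, and the
endomorphisms that lift form an open, hence closed, subgroup of $\End({\bar M}_{y'}[p^\infty])$. So $\rho(\beta_\infty)^{-1}$ lifts for every $m$, and thus lifts to $R$.

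The $\Q_p$-span of the elements $\rho(\beta_\infty)^{-1}$ contains $B^0\otimes_FF_\q$ for all primes $\q\ne\p$ above $p$. Therefore the summands of $\g$ belonging to these $\q$ are spanned by
horizontal Frobenius-invariant sections. So the active summand belongs to $\p$.
\end{proof}

\section{Lifts}
\label{lifts}

\begin{thm}
\label{classification}
Suppose $L$ is a finitely generated field of characteristic $p$, and $A$ is an abelian variety over $L$ of dimension $g\ge2$ with $\End(A_{\bar L})=\Z$. Suppose that for one prime $\ell\ne p$, all
the simple factors of $G_\ell(A)$ over ${\bar\Q}_\ell$ have type $A_1$. Then there is a datum $(F,B,\p)$ with $2^{[F:\Q]}=2g$ such that, in the notation of Proposition \ref{mumford},
$A_{\bar L}$ is isogenous to ${\bar M}_\xi$ for some $\xi\in Y({\bar L})$ lying over the generic point of $Y$.
\end{thm}

\begin{proof}
By the theorems of Zarhin and Mori (see \cite{Zarhin} and XII.2.5 of \cite{MB}), the group $G_\ell(A)$ is reductive and its commutant is $\End(A_{\bar L})\otimes\Q_\ell=\Q_\ell$. So it acts
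absolutely irreducibly, and its center consists of scalars. Spread $A$ out to an abelian scheme $\cA$ over a variety $X$ over $k$ whose function field is the compositum $Lk\subseteq{\bar L}$. The
geometric monodromy group has determinant one, and it is normal in the arithmetic monodromy group with commutative quotient. Its identity component is thus the derived group of $G_\ell(A)$, so $\cA$
is of Mumford type.

Choose a curve $C^\circ\to X$ over which $\cA$ has the same $\ell$-adic monodromy group. To do so, apply Bertini's irreducibility theorem to the finite covering of $X$ defined by the Frattini subgroup of
that compact $\ell$-adic Lie group. By Lemma \ref{good}, the pullback of $\cA$ to a finite covering of $C^\circ$ extends to an abelian scheme $\cA'$ over a projective curve $C$. By Proposition
\ref{rational}, some $(\cA',y)$ has a datum $(F,B,\p)$. By Proposition \ref{mumford}, $({\bar M},y')$ has the same datum.

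The abelian varieties $\cA'_y$ and ${\bar M}_{y'}$ are supersingular of the same dimension, so they are isogenous. By the Skolem-Noether theorem, there is a quasi-isogeny between them that respects the
identifications of their endomorphism algebras with $\Cor(B)$. It respects $\g$ and the active summands. Corollary \ref{corr} gives a correspondence between $\cA'$ and ${\bar M}$.

Take a fiber of this correspondence at a point that lies over $C^\circ$ and is not supersingular. By Theorem \ref{indep}iii, it is a quasi-isogeny $\cA_x\to{\bar M}_{x'}$ that carries $\g(\cA)_x$ to
$\g({\bar M})_{x'}$, for some $x\in X(k)$ and $x'\in Y(k)$. Apply Proposition \ref{transport} to an arc of $X$ centered at $x$ and the arc of $Y$ at $x'$. We obtain a $k$-embedding of $Lk$ in $k((s))$, and an
isogeny from $A$ to a fiber of ${\bar M}$ over $k((s))$. This fiber and this isogeny are defined over a finitely generated ${\bar L}$-subalgebra of an algebraic closure of $k((s))$. Specializing to an
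${\bar L}$-point of that algebra gives $\xi\in Y({\bar L})$ and an isogeny $A_{\bar L}\to{\bar M}_\xi$. Since $\End(A_{\bar L})=\Z$, the point $\xi$ is not defined over $k$.
\end{proof}

\begin{thm}
\label{main}
Suppose $A$ satisfies the hypotheses of Theorem \ref{classification}. Then $A$ satisfies the Mumford-Tate conjecture, with one lift that works for all $\ell\ne p$.
\end{thm}

\begin{proof}
Let $\xi$ be as in Theorem \ref{classification}, and let $W'\subset{\bar W}$ be as in the proof of Proposition \ref{mumford}. Since $\cY_U$ is smooth, $\xi$ lifts to a point ${\tilde\xi}$ with values in the
complete discrete valuation ring $W'\otimes_WW({\bar L})\subset{\bar W}$. This point factors through the local ring of $\cY_U$ at the generic point of $Y$, where $M$ has good reduction. So
${\tilde A}={\tilde\xi}^*M$ is a lift of $A$.

The generic fiber of ${\tilde\xi}$ lies over the generic point of $Y_U$. If the embedding of ${\bar W}$ in $\C$ is compatible with the given embedding of ${\bar\Q}$, it follows that $MT({\tilde A}_\C)=G$. The
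subgroup $MT({\tilde A}_\C)\times\Q_\ell$ of $\GL(V_\ell({\tilde A}))$ does not depend on the embedding, since Hodge classes on abelian varieties are absolute \cite{Hodge}. On the other hand, $G_\ell(A)$ is generated
by the scalars and the identity component of the geometric monodromy group. Since $\xi$ is generic, Proposition \ref{mumford} identifies the latter with $\rho(D^1)\times\Q_\ell$. Therefore
$G_\ell(A)=G\times\Q_\ell$.
\end{proof}

\begin{cor}
Suppose $A$ is an abelian fourfold over a finitely generated field of characteristic $p>0$. Then $A$ satisfies the weak Mumford-Tate conjecture. If $A$ is of cohomological Mumford type, then it satisfies the
Mumford-Tate conjecture.
\end{cor}

\begin{proof}
If $A$ is of cohomological Mumford type, then $G_\ell(A)$ acts absolutely irreducibly, so $\End(A_{\bar L})=\Z$ and Theorem \ref{main} applies. For all other fourfolds, the weak conjecture is Theorem 1.8 of \cite{BJ}.
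\end{proof}

\begin{rem}
By Theorem \ref{classification}, an abelian variety satisfying its hypotheses is geometrically isogenous to one that is defined over a global field and has good reduction everywhere. If $n=[F:\Q]$ and
$d=[F_\p:\Q_p]$, the proof of Lemma \ref{slopes} shows that its Newton slopes are $j/d$ for $0\le j\le d$, with multiplicities $2^{n-d}\binom dj$. Every totally real field $F$ of odd degree at least $3$ occurs, with every
prime $\p$ above $p$: take $B$ ramified exactly at $\p$ and the real places, and apply Proposition \ref{mumford}. In particular, there are non-ordinary examples in every characteristic.
\end{rem}

\end{document}
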